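\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}
\newcommand{\D}{\Delta}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{A stability property for projections of small norm in $L_p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

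\begin{abstract}
Let $1<p<\infty$. We show that a projection of norm at most $1+\e\le2$ on a separable $L_p$-space lies within $C\e^\theta$ of a contractive projection, where $C$ and $\theta>0$ depend only on $p$. For small $\e$ its range is therefore $(1+C\e^\theta)$-isomorphic to an $L_p$-space. This extends to all $1<p<\infty$ a theorem of Zippin on projections in $\ell_1^n$, and gives the converse of theorems of Schechtman and Alspach. It also follows that, for $\lambda$ close to $1$, every separable infinite-dimensional $\mathcal L_{p,\lambda}$-space is isomorphic to $\ell_p$ or to $L_p[0,1]$.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the following problem on complemented subspaces of $L_p$, $1<p<\infty$, $p\ne2$. Let $X$ be the range of a projection of norm at most $1+\e$ on $\ell_p^n$, $\ell_p$ or $L_p[0,1]$. Is there a measure $\nu$ such that
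\begin{equation}\label{Q}
d(X,L_p(\nu))\le 1+\varphi_p(\e),
\end{equation}
where $d$ is the Banach--Mazur distance, $\varphi_p$ depends only on $p$, and $\varphi_p(\e)\to0$ as $\e\to0$?

Some restriction on the norm is needed, since $L_p[0,1]$ has uncountably many mutually non-isomorphic complemented subspaces \cite{BRS}. The case $\e=0$ is classical. It is due to Douglas and Ando, and for general measures to Tzafriri and to Bernau and Lacey.

\begin{theorem}\cite{Dou,An,Tz,BL}\label{ando}
Let $1\le p<\infty$. A closed subspace of $L_p(\mu)$ is the range of a contractive projection if and only if it is isometric to a space $L_p(\nu)$.
\end{theorem}

The ``if'' part is stable under small perturbations. This comes from work of Dor for $p=1$, of Schechtman for copies of $\ell_p^k$, and of Alspach in general.

\begin{theorem}\cite{Dor,Sch,Al}\label{DSA}
Let $1\le p<\infty$ and $\gamma>0$. There is $\e>0$ such that every subspace of $L_p[0,1]$ which is $(1+\e)$-isomorphic to a space $L_p(\nu)$ is the range of a projection of norm at most $1+\gamma$.
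\end{theorem}

Problem \eqref{Q} asks whether the ``only if'' part is stable too. For $X$ of a fixed finite dimension this follows from Theorem~\ref{ando} by compactness, but the resulting bound depends on the dimension. The closest earlier result is for $p=1$.

\begin{theorem}\cite{Z}\label{zippin}
For every $\gamma>0$ there is $\e>0$ such that, for all $n$ and $k$, the range $X$ of a projection of rank $k$ and norm at most $1+\e$ on $\ell_1^n$ satisfies $d(X,\ell_1^k)\le1+\gamma$.
\end{theorem}

Infinite-dimensional subspaces of $L_1$ were then treated by Alspach and Johnson \cite{AJ}. We refer to \cite{JS} for the finite-dimensional background. For $1<p<\infty$, $p\ne2$, the problem has, to our knowledge, remained open even in $\ell_p^n$. One difference between the two cases is that every operator on $L_1$ is dominated by a positive operator of the same norm, which is false on $L_p$.

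There are also uniform results for projections with small kernels. Popov \cite{Po} showed that a projection of $L_p[0,1]$, $p\ne 2$, onto a proper rich subspace (for instance, one of finite codimension) has norm at least $k_p>1$, and Franchetti \cite{F} identified the best $k_p$. Popov and Randrianantoanina \cite{PR} obtained such a gap in the Lorentz spaces $L_{w,p}$ with $p>2$. They multiply a simple function $x$ by $3$ on a quarter of each level set and by $-1$ on the rest. The resulting function $y$ has mean zero on each level set, yet the derivative of $\|\lambda x+y\|^p$ at $\lambda=0$ is at least a multiple of $3^{p-1}-3>0$.

We use this idea to answer \eqref{Q} affirmatively, with $\varphi_p(\e)=C\e^\theta$ for small $\e$. In fact the projection itself is within $C\e^\theta$ of a contractive projection in operator norm (Theorem~\ref{main}). The scalars may be real or complex, and the only assumption on the range is separability.

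The function from \cite{PR} enters in Lemma~\ref{skew}, where independent random choices take the place of narrowness. The lemma says that if disjoint functions are individually close to $X$, then their whole span is close to $X$, however many of them there are. This allows us to build large copies of $\ell_p^k$ near $X$ without accumulating errors.

Several other ingredients have known antecedents. The use of the duality map to produce lattice operations goes back to the proofs of Theorem~\ref{ando}. Alternating between enlarging an approximate structure and reducing its error is the strategy of Kitaev \cite{Ki} for finite-dimensional approximate $C^*$-algebras. A separation argument turns weighted estimates into individual ones in \cite{Dor}. Representing operators by families of measures is in the spirit of \cite{Ka}, and averaging an almost commuting projection is standard in perturbation theory, cf.\ \cite{Ch}.

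The last section contains the consequences for complemented subspaces and for $\mathcal L_{p,\lambda}$-spaces.

\section{Preliminaries}

Let $1<p<\infty$, $1/p+1/q=1$ and $L_p=L_p(\Omega,\mu)$. The letters $H,H'$ stand for spaces $\ell_2^N$, with norm $|\cdot|$. We pair $L_p(H)$ with $L_q(H)$ by $\ip FG=\int(F,G)_H\,d\mu$ and take adjoints with respect to this pairing. The {\it duality map}
$$JF=|F|^{p-2}F$$
is a homeomorphism of $L_p(H)$ onto $L_q(H)$, with $J^{-1}G=|G|^{q-2}G$. It satisfies $\ip F{JF}=\|F\|^p$ and $\|JF\|=\|F\|^{p-1}$. A bounded function is identified with the operator of multiplication by it. Quotients of functions are set equal to $0$ where the denominator vanishes.

Let $g_k$ be independent real or complex Gaussian variables, according to the scalar field, normalized in $L_p$. The map $(f_k)\mapsto\sum g_kf_k$ embeds $L_p(H)$ isometrically into a scalar $L_p$-space. This has two standard consequences. First, an operator from a subspace of $L_p$ to $L_p$ keeps its norm when applied coordinatewise to $H$-valued functions. Second, $L_p(H)$ is uniformly convex of power type, uniformly in $H$. Thus for $0<\de\le1$,
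\begin{equation}\label{uc}
\|F\|=1,\ \ \|F'\|\le1+\de,\ \ \re\ip{F'}{JF}\ge1-\de
\ \Longrightarrow\ \|F-F'\|\le C\de^\theta .
\end{equation}
The same holds in $L_q(H)$.

Here and below, $C\ge1$ and $\theta\in(0,1]$ are constants which {\it depend only on $p$} and may change from one occurrence to the next.

Until the end of Section~\ref{blocks} we fix $0<\e\le1$ and a projection $P$ on $L_p$ with $\|P\|\le1+\e$. We write $X=\ran P$ and
$$\D(F)=\|F-PF\|,\qquad \D^*(G)=\|G-P^*G\|$$
for $F\in L_p(H)$ and $G\in L_q(H)$. These are seminorms, bounded by three times the norm. In particular, the lemmas below which involve a parameter $\de$ are trivial for $\de>1$. We call a quantity {\it small} if it is at most $C\e^\theta$, and write $S\approx T$ if the norm of $S-T$ is small.

\begin{defn}
A subspace $Y\subset L_p$ is {\it $\de$-near $X$} if $\D(y)\le\de\|y\|$ for all $y\in Y$. A {\it block subspace} is the span of a finite, possibly empty, family of disjointly supported functions.
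\end{defn}

\begin{lem}\label{dual}
Let $\de\ge\e$.
\begin{itemize}
\item[$(i)$] If $\|F\|\le1$ and $\D(F)\le\de$, then $\D^*(JF)\le C\de^\theta$. If $\|G\|\le1$ and $\D^*(G)\le\de$, then $\D(J^{-1}G)\le C\de^\theta$.
\item[$(ii)$] If $E$ is a contractive projection whose range is $\de$-near $X$, then $\|E-EP\|\le C\de^\theta$.
\end{itemize}
\end{lem}

\begin{proof}
$(i)$ If $\|F\|\le\de^{1/2}$, then $\D^*(JF)\le3\de^{(p-1)/2}$. Otherwise we normalize, so that $\|F\|=1$ and $\D(F)\le\de^{1/2}$. Then $\|P^*JF\|\le1+\e$ and
$\re\ip F{P^*JF}=\re\ip{PF}{JF}\ge1-\de^{1/2}$, and \eqref{uc} in $L_q(H)$ applies. The second statement is symmetric.

$(ii)$ Let $g\in\ran E^*$ have norm one and put $y=J^{-1}g$. Then $\ip{Ey}g=\ip yg=1$, so $Ey=y$ by strict convexity. By $(i)$, $\D^*(g)\le C\de^\theta$. Hence $\|(I-P^*)E^*\|\le C\de^\theta$.
\end{proof}

\section{Main result}

\begin{theorem}\label{main}
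For every $1<p<\infty$ there are $C,\theta>0$ with the following property. If $0<\e\le1$ and $P$ is a projection on a real or complex space $L_p(\mu)$, with separable range and $\|P\|\le1+\e$, then there is a contractive projection $E$ on $L_p(\mu)$ such that
$$\|P-E\|\le C\e^\theta .$$
\end{theorem}

The proof rests on two propositions. In both of them $p>2$, and $\e$ is below a threshold depending only on $p$. The first approximates any finite family in $X$ on average, with an error independent of the size of the family.

\begin{prop}\label{approx}
There is $\ka=C\e^\theta$ such that for all $m$ and all $y_1,\dots,y_m\in X$ there is a block subspace $Y$, which is $\ka$-near $X$, with
$$\sum_{j=1}^m\dist(y_j,Y)^p\le\ka^p\sum_{j=1}^m\|y_j\|^p .$$
\end{prop}

The second, which is deduced from the first, provides a single $\sigma$-algebra that serves all of $X$.

\begin{prop}\label{algebra}
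Let $\mu$ be a Borel probability measure on $\Omega=[0,1]$. There is a $\sigma$-algebra $\cA$ of Borel sets such that:
\begin{itemize}
\item[$(i)$] $PbP\approx bP$ for every $\cA$-measurable $b:\Omega\to[-1,1]$;
\item[$(ii)$] for every Borel $a:\Omega\to[-1,1]$ there is an $\cA$-measurable $b:\Omega\to[-1,1]$ with $PaP\approx bP$.
\end{itemize}
\end{prop}

We begin by deriving the theorem. Proposition~\ref{algebra} is proved next, and Proposition~\ref{approx} in Section~\ref{blocks}.

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $P\neq0$ and that $\e$ is below any given threshold depending on $p$, since otherwise $E=0$ will do. For $p=2$ take the orthogonal projection onto $X$ and use Lemma~\ref{dual}$(ii)$. As $X$ is reflexive, $P^*$ also has separable range, so by duality we may assume $p>2$.

Let $W$ be a separable closed sublattice containing $X$ and $J^{-1}(\ran P^*)$, and let $E_W$ be a contractive projection onto $W$. By strict convexity $E_W^*$ fixes $J(W)$, so $P=E_WP=PE_W$. It is therefore enough to approximate $P|_W$ and compose with $E_W$. Thus we may assume that $\mu$ is a Borel probability measure on $[0,1]$. Let $\cA$ be given by Proposition~\ref{algebra}.

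We first perturb $P$ so that it commutes with $L_\infty(\cA)$. Let $\sigma$ be an $\cA$-measurable function with values $\pm1$. Then $(I-P)\sigma P\approx0$. If $g\in\ran P^*$ has norm one, then $\D(J^{-1}g)$ is small by Lemma~\ref{dual}$(i)$. Hence so is $\D(\sigma J^{-1}g)$, and by the same lemma so is $\D^*(\sigma g)$. This shows that $P\sigma(I-P)\approx0$. Therefore $\sigma P\sigma\approx P$, uniformly in $\sigma$.

The closed convex hull of the operators $\sigma P\sigma$ is compact in the weak operator topology. By the Markov--Kakutani theorem it contains a common fixed point $P_1$ of the maps $T\mapsto\sigma T\sigma$. Then $P_1\approx P$, and $P_1$ commutes with $L_\infty(\cA)$. For $V=2P_1-I$ we have $V^2\approx I$, so the binomial series defines
\begin{equation}\label{riesz}
Q=\tfrac12\big(I+V(V^2)^{-1/2}\big).
\end{equation}
This is a projection which commutes with $L_\infty(\cA)$, and $Q\approx P$. Put $Z=\ran Q$.

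Write $\bbE_\cA$ for the conditional expectation, and $S(z)=\{\bbE_\cA|z|^p>0\}$. Let $(z_k)$ be dense in the unit ball of $Z$, and put
$$w=\sum_k2^{-k}\chi_{S(z_k)\setminus\bigcup_{l<k}S(z_l)}\,z_k\in Z .$$
Every element of $Z$ vanishes outside $S(w)=\bigcup_kS(z_k)$. By the conditional H\"older inequality,
$$Ef=\frac{\bbE_\cA(f\,\overline{Jw})}{\bbE_\cA|w|^p}\,w$$
is a contractive projection. Its range consists of the $\cA$-measurable multiples of $w$ that belong to $L_p$, so it is contained in $Z$.

We claim that $\ran E=Z$. If not, there is $z\in Z$ with $\|z\|=1$ and $Ez=0$. The function $y=(\bbE_\cA|z|^p/\bbE_\cA|w|^p)^{1/p}w$ is then a unit vector in $Z$, and
\begin{equation}\label{fibre}
\bbE_\cA|y|^p=\bbE_\cA|z|^p,\qquad \bbE_\cA(z\,\overline{Jy})=0 .
\end{equation}
Let $a$ and $b$ be as in Proposition~\ref{algebra}$(ii)$. For unit vectors $f,g\in Z$ we have $Pf\approx f$ and $P^*Jg\approx Jg$, and so
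$$\ip{af}{Jg}\approx\ip{PaPf}{Jg}\approx\ip{bf}{Jg}.$$
Apply this to the pairs $(z,z)$, $(y,y)$ and $(z,y)$. By \eqref{fibre}, both $\int a(|z|^p-|y|^p)\,d\mu$ and $\int az\overline{Jy}\,d\mu$ have small modulus. Since $a$ is arbitrary, $\int\big||z|^p-|y|^p\big|\,d\mu$ and $\int|z||y|^{p-1}d\mu$ are small. This is impossible, because
$$\int|z||y|^{p-1}d\mu\ge\int\min(|z|,|y|)^p\,d\mu
=1-\frac12\int\big||z|^p-|y|^p\big|\,d\mu .$$

Thus $\ran E=Z$, which is $C\e^\theta$-near $X$. By Lemma~\ref{dual}$(ii)$,
$E\approx EP\approx EQ=Q\approx P$.
\end{proof}

For Proposition~\ref{algebra} we attach a measure to each point of $\Omega$. The norm of a measure is its total variation.

\begin{lem}\label{kernel}
In the setting of Proposition~\ref{algebra}, there is a Borel family $(\nu_s)_{s\in\Omega}$ of positive measures on $\Omega$, of mass at most one, such that the functions
$$\La a(s)=\int a\,d\nu_s,\qquad \omega(s)=\int\|\nu_s-\nu_t\|\,d\nu_s(t)$$
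satisfy
\begin{align}
PaP&\approx(\La a)P\quad\text{for every Borel }a:\Omega\to[-1,1],\label{K1}\\
\omega P&\approx0.\label{K2}
\end{align}
\end{lem}

\begin{proof}
We may assume $X\ne\{0\}$. Let $\ka$ be as in Proposition~\ref{approx}. In this proof $Y$ ranges over the block subspaces which are $\ka$-near $X$. For each $Y$ fix normalized Borel functions $u_i$ which span it and have disjoint supports $A_i$. Then $E_Yf=\sum_i\ip f{Ju_i}u_i$ is a contractive projection onto $Y$. Put $\nu^Y_s=|u_i|^p\mu$ if $s\in A_i$, and $\nu_s^Y=0$ if $s\notin\bigcup A_i$. With $\La_Ya(s)=\int a\,d\nu_s^Y$ we have
\begin{equation}\label{module}
E_Y(au)=(\La_Ya)u\qquad(u\in Y).
\end{equation}

Let $(y_j)$ be dense in the unit sphere of $X$. For each $m$, the convex hull of the vectors $(\dist(y_j,Y)^p)_{j\le m}$ meets $(-\infty,(2\ka)^p)^m$. Otherwise separation would give a probability vector $(\lambda_j)$ with $\sum\lambda_j\dist(y_j,Y)^p\ge(2\ka)^p$ for all $Y$, contrary to Proposition~\ref{approx} for the vectors $\lambda_j^{1/p}y_j$. Since $\|y-E_Yy\|\le2\dist(y,Y)$, we obtain finitely supported probability measures $\pi_m$ with
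\begin{equation}\label{pi}
\limsup_{m\to\infty}\int\|y-E_Yy\|\,d\pi_m(Y)\le4\ka\|y\|\qquad(y\in X).
\end{equation}

Put $\nu_s^m=\int\nu_s^Yd\pi_m(Y)$, and let $(a_k)$ be dense in the unit ball of the real space $C[0,1]$. The functions $s\mapsto(2^{-k}\int a_k\,d\nu^m_s)_k$ form a bounded sequence in $L_2(\mu;\ell_2)$. By Mazur's theorem, suitable convex combinations of its tails converge almost everywhere. Passing to these combinations preserves \eqref{pi}. So we may assume that $\nu_s^m$ has a weak$^*$ limit $\nu_s$ for all $s$ outside a Borel null set $N$. Put $\nu_s=0$ for $s\in N$. The family $(\nu_s)$ is Borel, and so is the function $\|\nu_s-\nu_t\|=\sup_k|\La a_k(s)-\La a_k(t)|$.

Let $y\in X$, $\|y\|=1$, $|a|\le1$ and $z=P(ay)$. By \eqref{module} with $u=E_Yy$,
$$\|z-(\La_Ya)y\|\le\|z-E_Yz\|+\|E_YP-E_Y\|+2\|y-E_Yy\| .$$
The middle term is small by Lemma~\ref{dual}$(ii)$. Integrating against $\pi_m$ and using \eqref{pi}, we get \eqref{K1} for continuous $a$. By dominated convergence, the class of $a:\Omega\to[-1,1]$ satisfying this estimate, with the same constants, is closed under pointwise limits of sequences. This proves \eqref{K1}.

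Let $e_Y(s,t)=0$ if $s$ and $t$ lie in the same set $A_i$, and $e_Y(s,t)=1$ otherwise. Put $g_Y(s)=\int e_Y(s,t)\,d\nu_s(t)\in[0,1]$. On $A_i$ we have $g_Y=\La a$ with $a=\chi_{\Omega\setminus A_i}$. Since $Pu_i\approx u_i$, \eqref{K1} gives
$$g_Yu_i=(\La a)u_i\approx P(au_i)=0 .$$
By disjointness, $\|g_Yu\|\le C\e^\theta\|u\|$ for all $u\in Y$. Hence
\begin{equation}\label{gY}
\|g_Yy\|\le C\e^\theta\|y\|+\|y-E_Yy\|\qquad(y\in X).
\end{equation}
For $s,t\notin N$, weak$^*$ lower semicontinuity of the norm yields
$\|\nu_s-\nu_t\|\le2\liminf_m\int e_Y(s,t)\,d\pi_m(Y)$. So, by Fatou's lemma,
$$\omega\le2\liminf_m\int g_Y\,d\pi_m(Y)+2\La\chi_N .$$
Here $(\La\chi_N)P\approx P\chi_NP=0$ by \eqref{K1}. Now \eqref{K2} follows from Fatou's lemma, \eqref{gY} and \eqref{pi}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{algebra}]
Let $\psi=\omega+1-\La1\ge0$. By Lemma~\ref{kernel} there is $\tau=C\e^\theta$ with $\|\psi P\|\le\tau^3$, and we may assume $\tau<1/8$. By Lusin's theorem, $\{\psi\le\tau^2\}$ contains a set $G=\bigcup_lK_l$ of the same measure, where each $K_l$ is compact and $s\mapsto\nu_s$ is weak$^*$ continuous on $K_l$. Since $\chi_{\Omega\setminus G}\le\psi/\tau^2$ almost everywhere, we get, using \eqref{K1} for the second relation,
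\begin{equation}\label{core}
\chi_{\Omega\setminus G}P\approx0,\qquad(\La\chi_{\Omega\setminus G})P\approx0 .
\end{equation}

Put $B_s=\{t\in\Omega:\|\nu_s-\nu_t\|\le\tau\}$. For $s\in G$, Markov's inequality gives
$$\nu_s(B_s)\ge1-\tau^2-\tau\ge1-2\tau .$$
Suppose that $s,t\in G$ and $\|\nu_s-\nu_t\|\le4\tau$. Then $\nu_s(B_t)\ge1-6\tau$, so $B_s$ and $B_t$ intersect, and therefore $\|\nu_s-\nu_t\|\le2\tau$. It follows that
$$s\sim t\iff\|\nu_s-\nu_t\|\le2\tau$$
is an equivalence relation on $G$. Let $\cA$ consist of the Borel sets $A$ for which $A\cap G$ is a union of equivalence classes.

$(i)$ Let $b$ be $\cA$-measurable with $|b|\le1$. If $s\in G$, then $b=b(s)$ on $B_s\cap G$, so $|\La b(s)-b(s)|\le2(1-\nu_s(B_s\cap G))$. Thus, everywhere on $\Omega$,
$$|\La b-b|\le4\tau+2\La\chi_{\Omega\setminus G}+2\chi_{\Omega\setminus G}.$$
By \eqref{K1} and \eqref{core}, $PbP\approx(\La b)P\approx bP$.

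$(ii)$ First let $a$ be continuous. Put $b(s)=\sup\{\La a(t):t\in G,\ t\sim s\}$ for $s\in G$, and $b=\La a$ off $G$. For real $r$, the set $\{s\in G:b(s)>r\}$ is the union, over $k,l,n$, of the first projections of the compact sets
$$\{(s,t)\in K_k\times K_l:\ \|\nu_s-\nu_t\|\le2\tau,\ \La a(t)\ge r+1/n\}.$$
So $b$ is Borel. It is constant on classes, hence $\cA$-measurable, and $|b-\La a|\le2\tau$. By \eqref{K1}, $\|PaP-bP\|\le C\e^\theta$.

The pairs $(a,b)$ satisfying this last estimate form a weak$^*$ compact subset of the product of the real unit balls of $L_\infty(\mu)$ and $L_\infty(\cA,\mu)$. The continuous functions are weak$^*$ dense in the first ball. Hence every $a$ occurs in such a pair.
\end{proof}

\section{Proof of Proposition~\ref{approx}}\label{blocks}

Throughout this section $p>2$. We start with the lemma that carries the idea of \cite{PR}.

\begin{lem}\label{skew}
Let $\de\ge\e$, and let $u_1,\dots,u_n$ be disjointly supported functions with $\D(u_i)\le\de\|u_i\|$ for all $i$. Then their span is $C\de^\theta$-near $X$.
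\end{lem}

\begin{proof}
Let $h$ be a random variable equal to $\lambda+3$ with probability $1/4$ and to $\lambda-1$ with probability $3/4$. Then $\bbE h=\lambda$, while $\bbE\,|h|^{p-2}h$ equals $(3^{p-1}-3)/4>0$ at $\lambda=0$. So we can fix $\lambda<0$, depending only on $p$, for which
$$c=-\frac{(\bbE h)(\bbE\,|h|^{p-2}h)}{\bbE|h|^p}>0 .$$

Let $y$ be a unit vector in the span. After rescaling the $u_i$, we have $y=\sum u_i$. Then $\re\ip{Py}{Jy}=\alpha+\beta$, where
$$\alpha=\sum_i\re\ip{Pu_i}{Ju_i}\ge1-\de,\qquad
\beta=\sum_{i\ne j}\re\ip{Pu_i}{Ju_j}.$$
Let $h_i$ be independent copies of $h$ and put $\tilde y=\sum h_iu_i$. By disjointness, $J\tilde y=\sum|h_i|^{p-2}h_iJu_i$ and $\bbE\|\tilde y\|^p=\bbE|h|^p$. Therefore
$$(\alpha-c\beta)\,\bbE|h|^p=\bbE\re\ip{P\tilde y}{J\tilde y}\le(1+\e)\,\bbE|h|^p .$$
Thus $\beta\ge-2\de/c$ and $\re\ip{Py}{Jy}\ge1-C\de$. Now apply \eqref{uc}.
\end{proof}

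The next two lemmas show that $X$ is almost closed under certain pointwise operations.

\begin{defn}
Let $u\in L_p(H)$. A {\it $\de$-multiplier} of $u$ is a measurable function $a:\Omega\to[-1,1]$ with $\D(au)\le\de$.
\end{defn}

\begin{lem}\label{ratio}
Let $\de\ge\e$, $u\in L_p(H)$ and $v\in L_p(H')$. Suppose that $\|u\|\le1$, $|v|\le|u|$ and $\D(u),\D(v)\le\de$. Then $a=|v|/|u|$ is a $C\de^\theta$-multiplier of $u$.
\end{lem}

\begin{proof}
For $r>0$, apply Lemma~\ref{dual}$(i)$ to $(u,rv)/(1+r)\in L_p(H\oplus H')$. The first component of $J(u,rv)$ is $g_r=(1+r^2a^2)^{(p-2)/2}Ju$, so
$$\|g_r\|\le(1+r)^{p-1},\qquad\D^*(g_r)\le C\de^\theta(1+r)^{p-1}.$$
Put $\rho=(p-2)/(p-1)\in(0,1)$. Then $J^{-1}g_r=(1+r^2a^2)^{\rho/2}u$, and the second half of Lemma~\ref{dual}$(i)$ gives
\begin{equation}\label{power}
\D\big((1+r^2a^2)^{\rho/2}u\big)\le C\de^\theta(1+r).
\end{equation}
By a change of variable there is $c_\rho\in(0,\infty)$ with
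$$c_\rho\,a=\int_0^\infty\frac{(1+r^2a^2)^{\rho/2}-1}{r^2}\,dr .$$
As $0\le a\le1$, the integrand is at most $\min(1,r^{\rho-2})$. Restricting the integral to $[1/R,R]$, where $R\ge1$, therefore changes it by at most $CR^{\rho-1}$. With \eqref{power} we obtain $\D(au)\le C(R^{\rho-1}+R\de^\theta)$. Take $R=\de^{-\theta/2}$.
\end{proof}

\begin{lem}\label{lip}
Let $\de\ge\e$ and $u\in L_p(H)$, with $\|u\|\le1$ and $\D(u)\le\de$. Let $a_1,\dots,a_k$, $k\le5$, be $\de$-multipliers of $u$. If $\phi:[-1,1]^k\to\bbR$ is $L$-Lipschitz and bounded by $L$, then
$$\D\big(\phi(a_1,\dots,a_k)u\big)\le CL\de^\theta .$$
\end{lem}

\begin{proof}
Let $a$ be a $\de$-multiplier and $|s|\le2$. Lemma~\ref{ratio} with $v=(a-s)u/3$ gives $\D(|a-s|u)\le C\de^\theta$. For an integer $n\ge1$ and $s\in[-1,1]\cap n^{-1}\mathbb Z$ consider
$$h_s(t)=(1-n|t-s|)_+=\tfrac n2\big(|t-s-\tfrac1n|-2|t-s|+|t-s+\tfrac1n|\big).$$
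Then $h_s(a)$ is a $Cn\de^\theta$-multiplier. If $k=1$, then $\phi$ is uniformly within $L/n$ of $\sum_s\phi(s)h_s$, so
$\D(\phi(a)u)\le CL(n^{-1}+n^2\de^\theta)$. Optimizing in $n$ settles this case.

The case $k=1$ covers squares. By polarization, the product of two $\de$-multipliers is then a $C\de^\theta$-multiplier. Using this at most four times, we see that $h_{s_1}(a_1)\cdots h_{s_k}(a_k)$ is a $Cn\de^\theta$-multiplier. Interpolating $\phi$ by these products gives the bound $CL(n^{-1}+n^{k+1}\de^\theta)$, and we optimize again.
\end{proof}

We regard an $m$-tuple $\bz=(z_1,\dots,z_m)$ of functions as an element of $L_p(\ell_p^m)$, so that $\|\bz\|^p=\sum\|z_j\|^p$. If $Y$ is a block subspace, then every $\bz\in Y^m$ can be written as
\begin{equation}\label{rep}
\bz=\sum_iu_i\otimes c_i ,
\end{equation}
where the $u_i\in Y$ are nonzero and disjointly supported and the $c_i$ are unit vectors of $\ell_p^m$. In this representation $\|\bz\|^p=\sum\|u_i\|^p$.

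We first merge two block subspaces, at the price of moving further from $X$.

\begin{lem}\label{merge}
Let $\de\ge\e$, and let $Y_1,Y_2$ be block subspaces which are $\de$-near $X$. Let $\bz_1\in Y_1^m$ and $\bz_2\in Y_2^m$, with $\|\bz_1\|+\|\bz_2\|\le1$. Then there is a block subspace $Y$, which is $C\de^\theta$-near $X$, with $\dist(\bz_1+\bz_2,Y^m)\le C\de^\theta$.
\end{lem}

\begin{proof}
Write $\bz_1=\sum_{i\ge1}u_i\otimes c_i$ and $\bz_2=\sum_{j\ge1}v_j\otimes c_j'$ as in \eqref{rep}. Let $A_i$ and $B_j$ be the supports of $u_i$ and $v_j$. Put also $A_0=B_0=\Omega$ and $c_0=c_0'=0$. Let $u=\sum u_i$, $v=\sum v_j$ and $w=(u,v)\in L_p(\ell_2^2)$. Then $\|w\|\le1$ and $\D(w)\le\de$. Define
$$\xi=|w|^{-2}\big(|u|^2,\ \re u\bar v,\ \operatorname{Im}u\bar v\big):\Omega\to[-1,1]^3 .$$
If $|\alpha|^2+|\beta|^2\le1$, then $|\alpha u+\beta v|^2/|w|^2$ is a $C\de^\theta$-multiplier of $w$, by Lemmas~\ref{ratio} and~\ref{lip}. By polarization, so are the three coordinates of $\xi$. For any signs $r_i,r_j'$, so are
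$$\zeta=\sum_{i\ge1}r_i|u_i|/|w|,\qquad\zeta'=\sum_{j\ge1}r_j'|v_j|/|w| .$$
Indeed, $\zeta=(|u^+|-|u^-|)/|w|$ with $u^\pm=\sum_{r_i=\pm1}u_i\in Y_1$, so Lemma~\ref{ratio} applies, and likewise for $\zeta'$.

Let $0<\tau\le1$, to be chosen below. Divide $\bbR^3$ into a grid of open cubes $K$ of side $\tau$. Let $N$ be the set of points of $\Omega$ at which $\xi$ is within $\tau^2$ of a face of the grid. By averaging over translates of the grid, we can arrange that
\begin{equation}\label{faces}
\int_N|w|^p\,d\mu\le6\tau .
\end{equation}
We keep only the cubes that meet $\xi(\{w\ne0\})$. There are at most $C\tau^{-3}$ of them. For each such $K$ let $\phi_K=\min(1,\tau^{-2}\dist(\cdot,\bbR^3\setminus K))$. Choose a value $e^K=(e_1^K,e_2^K)$ taken by $w/|w|$ on $\{w\ne0,\ \xi\in K\}$, and let $f_K=(w,e^K)_{\ell_2^2}$. The entries of the orthogonal projection onto the line through $w$ are affine functions of $\xi$. Hence
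\begin{equation}\label{line}
|w-f_Ke^K|\le C\tau|w|\qquad\text{on }\{\xi\in K\}.
\end{equation}

If the first coordinate is at least $\tau$ throughout $K$, let $I_K$ be the set of all indices $i\ge1$. Otherwise let $I_K=\{0\}$; in that case $|u|^2\le2\tau|w|^2$ on $\{\xi\in K\}$. Define $I_K'$ in the same way for $v$, using one minus the first coordinate. The functions
$$g_{Kij}=\phi_K(\xi)\,\chi_{A_i\cap B_j}\,f_K\qquad(i\in I_K,\ j\in I_K')$$
are disjointly supported. Put
$$\bz=\sum_{K,i,j}g_{Kij}\otimes(e_1^Kc_i+e_2^Kc_j').$$
By \eqref{line}, the pointwise norm of $\bz_1+\bz_2-\bz$ is at most $C\tau^{1/2}|w|$ off $N$. On $N$ it is at most $C|w|$. So \eqref{faces} gives
\begin{equation}\label{zclose}
\|\bz_1+\bz_2-\bz\|\le C\tau^{1/p}.
\end{equation}

Fix $K$, and take independent random signs $r_i,r_j'$ ($i,j\ge0$). Let $\phi(t)=\max(-1,\min(1,t/\tau))$. If neither $I_K$ nor $I_K'$ is $\{0\}$, then
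$$\sum_{i,j}r_ir_j'\,g_{Kij}=\phi_K(\xi)\,\phi(\zeta)\,\phi(\zeta')\,f_K .$$
If $I_K=\{0\}$, the factor $\phi(\zeta)$ is replaced by the constant $r_0$, and similarly for $I_K'$. In every case the coefficient of $f_K$ is a $C\tau^{-2}$-Lipschitz function, bounded by one, of at most five $C\de^\theta$-multipliers of $w$. Since $P$ commutes with taking the inner product with $e^K$, Lemma~\ref{lip} gives
$$\D\Big(\sum_{i,j}r_ir_j'\,g_{Kij}\Big)\le C\tau^{-2}\de^\theta .$$
The products $r_ir_j'$ are orthonormal and $p>2$, so $\sum|t_{ij}|^p\le\bbE|\sum r_ir_j't_{ij}|^p$ for all scalars $t_{ij}$. We apply this pointwise to $(I-P)g_{Kij}$, integrate, and sum over $K$. The result is
$$\Big(\sum_{K,i,j}\D(g_{Kij})^p\Big)^{1/p}\le C\tau^{-5}\de^\theta .$$

With this value of $\theta$ choose $\tau=\de^{\theta/7}$, so that the right side is $C\tau^2$. Discard those $g_{Kij}$ for which $\D(g_{Kij})>\tau\|g_{Kij}\|$. The $p$-th powers of their norms add up to at most $(C\tau)^p$, so $\bz$ changes by at most $C\tau$. By Lemma~\ref{skew} and \eqref{zclose}, the span $Y$ of the remaining functions has the required properties.
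\end{proof}

The next lemma repairs the loss. The essential point is that $\de_0$ does not depend on $\eta$.

\begin{lem}\label{repair}
There is $\de_0=C\e^\theta\ge\e$ with the following property. Let $\eta>0$, let $Y$ be a block subspace which is $\eta$-near $X$, and let $\bz\in Y^m$. Then there is a block subspace $Y_0$, which is $\de_0$-near $X$, with
$$\dist(\bz,Y_0^m)\le(16\eta+\de_0)\|\bz\| .$$
\end{lem}

\begin{proof}
Assume $\|\bz\|=1$, and write $\bz=\sum_{i=1}^nu_i\otimes c_i$ as in \eqref{rep}. Put $x_i=Pu_i$, and consider $U=(u_i)$ and $F=(x_i)$ in $L_p(\ell_2^n)$. We have $\|U\|=1$, $\|F\|\le2$ and $\D(F)=0$. Applying $(I-P)|_Y$ coordinatewise gives $\|F-U\|\le\eta$. Set
$$a_i=|x_i|^2/|F|^2,\qquad u_i'=(2a_i-1)_+\,x_i .$$
Since $\sum a_i\le1$, the functions $u_i'$ are disjointly supported.

At a given point choose $k$ such that $u_i=0$ for all $i\ne k$. Then
$$\sum_{i\ne k}|u_i'|^2\le\sum_{i\ne k}|x_i|^2=(1-a_k)|F|^2\le|F-U|^2,$$
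and $|u_k'-x_k|\le2(1-a_k)|F|\le2|F-U|$. Thus $|(u_i')_i-U|\le4|F-U|$. As $p>2$, it follows that
\begin{equation}\label{moved}
\sum_i\|u_i'-u_i\|^p\le(4\eta)^p .
\end{equation}

For a choice of signs $r=(r_i)$ put $b_r=\sum_{r_i=1}a_i$. Apply Lemma~\ref{ratio} to $F/2$ and to the part of $F/2$ with $r_i=1$, and then Lemma~\ref{lip} to take the square. This gives $\D(b_rF)\le C\e^\theta$. Let $D_r$ be the diagonal isometry of $\ell_2^n$ with entries $r_i$. For independent random signs $2\,\bbE\,r_ib_r=a_i$, so
$$(a_ix_i)_i=2\,\bbE\,D_r(b_rF).$$
Since $D_r$ commutes with $P$, the quantity $\D((a_ix_i)_i)$ is small. Using $p>2$ again, we find $\tau=C\e^\theta\ge\e$ with
\begin{equation}\label{avg}
\sum_i\D(a_ix_i)^p\le\tau^{2p}.
\end{equation}

Let $M$ be the set of $i$ for which $\D(a_ix_i)\le\tau\|u_i\|$ and $\|u_i'-u_i\|\le\|u_i\|/2$. By \eqref{moved} and \eqref{avg},
$$\sum_{i\notin M}\|u_i\|^p\le\tau^p+(8\eta)^p .$$
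For $i\in M$, Lemma~\ref{lip} applied to $x_i/(2\|u_i\|)$ and $a_i$ yields
$$\D(u_i')\le C\tau^\theta\|u_i\|\le2C\tau^\theta\|u_i'\| .$$
By Lemma~\ref{skew}, the span $Y_0$ of $\{u_i':i\in M\}$ is $\de_0$-near $X$ for some $\de_0=C\e^\theta\ge\tau$.

At each point at most two of the functions $u_i'-u_i$ are nonzero. So \eqref{moved} gives $\|\sum_{i\in M}(u_i'-u_i)\otimes c_i\|\le8\eta$. Hence $\bz$ is within $16\eta+\tau$ of $\sum_{i\in M}u_i'\otimes c_i\in Y_0^m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{approx}]
Fix $\de_0$ as in Lemma~\ref{repair}. For $\by\in L_p(\ell_p^m)$ let
$$\varrho(\by)=\inf\{\dist(\by,Y^m):\ Y\text{ is a block subspace $\de_0$-near }X\}.$$
The function $\varrho$ is homogeneous and $1$-Lipschitz, and $\varrho(\by)\le\|\by\|$. We shall use that a nearest point to $\by$ in a subspace has norm at most $2\|\by\|$.

Let $Y_1,Y_2$ be block subspaces $\de_0$-near $X$, and let $\bz_k\in Y_k^m$. Lemma~\ref{merge} followed by Lemma~\ref{repair} shows that $\varrho(\bz_1+\bz_2)\le C\e^\theta(\|\bz_1\|+\|\bz_2\|)$. Taking for $\bz_k$ a nearest point to $\by_k$, we obtain $\eta=C\e^\theta\ge\de_0$, independent of $m$, such that
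\begin{equation}\label{subadd}
\varrho(\by_1+\by_2)\le\varrho(\by_1)+\varrho(\by_2)+\eta(\|\by_1\|+\|\by_2\|)
\end{equation}
for all $\by_1,\by_2\in L_p(\ell_p^m)$. From now on $\eta$ is fixed, and we assume $22\eta\le1/4$.

Let $\gamma_m=\sup\{\varrho(\by):\by\in X^m,\ \|\by\|\le1\}$. A line in $X$ is a block subspace, so $\gamma_1=0$. Splitting off the last coordinate and using \eqref{subadd}, we get
\begin{equation}\label{step}
\gamma_{m+1}\le\gamma_m+2\eta .
\end{equation}

Now let $\by\in X^m$ with $\|\by\|\le1$. Choose a block subspace $Y$, $\de_0$-near $X$, and $\bz\in Y^m$ with $\|\by-\bz\|\le\min(1,\gamma_m+\eta)$. Decompose
$$\by=P\bz+P(\by-\bz).$$
The two terms have norms at most $4$ and $2$. For the first, $\varrho(P\bz)\le\|P\bz-\bz\|\le2\eta$. The second belongs to $X^m$, so
$$\varrho(P(\by-\bz))\le2\gamma_m(\gamma_m+\eta)\le2\gamma_m^2+2\eta .$$
By \eqref{subadd}, $\gamma_m\le2\gamma_m^2+10\eta$. In particular,
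\begin{equation}\label{gap}
\gamma_m\le1/4\ \Longrightarrow\ \gamma_m\le20\eta .
\end{equation}
By \eqref{step}, \eqref{gap} and induction, $\gamma_m\le20\eta$ for every $m$. The proposition follows with $\ka=21\eta$.
\end{proof}

\begin{rem}
Lemma~\ref{skew} fails for $p=2$. The orthogonal projection of $\ell_2^n$ onto $\{\sum x_i=0\}$ moves each basis vector by only $n^{-1/2}$, but annihilates their sum. In the proof, $p=2$ would give $c=-(\bbE h)^2/\bbE h^2\le0$.
\end{rem}

\section{Remarks about complemented subspaces and $\mathcal L_p$-spaces}

We first state the answer to \eqref{Q}.

\begin{cor}\label{range}
Let $1<p<\infty$. There is $\e_p>0$ with the following property. If $0<\e\le\e_p$ and a separable subspace $X\subset L_p(\mu)$ is the range of a projection of norm at most $1+\e$, then for some measure $\nu$
$$d(X,L_p(\nu))\le1+C\e^\theta .$$
In particular, $d(X,\ell_p^k)\le1+C\e^\theta$ if $\dim X=k<\infty$, and otherwise $X$ is isomorphic to $\ell_p$ or to $L_p[0,1]$.
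\end{cor}

\begin{proof}
Let $P$ be the projection and let $E$ be given by Theorem~\ref{main}. The operator $T=EP+(I-E)(I-P)$ satisfies $T-I=(E-P)(2P-I)$, so $\|T-I\|\le C\e^\theta$. For small $\e$ it is invertible, and since $TP=ET$ it maps $X$ onto $\ran E$. Now apply Theorem~\ref{ando}. A separable infinite-dimensional space $L_p(\nu)$ is isomorphic to $\ell_p$ or to $L_p[0,1]$.
\end{proof}

Together with Theorem~\ref{DSA}, this shows that a subspace of $L_p[0,1]$ is almost contractively complemented if and only if it is almost isometric to an $L_p$-space, with uniform estimates in both directions.

A Banach space is an {\it $\mathcal L_{p,\lambda}$-space} if each of its finite-dimensional subspaces lies in a finite-dimensional subspace $F$ with $d(F,\ell_p^{\dim F})\le\lambda$. A space which has this property for {\it every} $\lambda>1$ is an $L_p$-space \cite{LP,Tz}. For the isomorphic conclusion, one value of $\lambda$ close to $1$ is enough.

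\begin{cor}
Let $1<p<\infty$ and $0<\e\le\e_p$. Every separable $\mathcal L_{p,1+\e}$-space $X$ is $(1+C\e^\theta)$-isomorphic to a space $L_p(\nu)$.
\end{cor}

\begin{proof}
Choose increasing subspaces $F_n\subset X$ with dense union, and isomorphisms $T_n:F_n\to\ell_p^{k_n}$ with $\|T_n\|\le1$ and $\|T_n^{-1}\|\le1+\e$. The ultraproduct $L$ of the spaces $\ell_p^{k_n}$ along a free ultrafilter is an $L_p$-space \cite{He}. The map $Ax=(T_nx)_n$ extends from $\bigcup F_n$ to an embedding of $X$ into $L$, so $X$ is reflexive. Define $B:L\to X$ by sending $(y_n)$ to the weak limit of $T_n^{-1}y_n$ along the ultrafilter. Then $BA=I$ and $\|A\|\|B\|\le1+\e$. Apply Corollary~\ref{range} to the projection $AB$.
\end{proof}

The theorem can also be stated with the error placed in the identity $P^2=P$.

\begin{cor}
Let $1<p<\infty$ and $0<\e\le1$. If $T$ is a contraction on a separable $L_p$-space and $\|T^2-T\|\le\e$, then $T$ is within $C\e^\theta$ of a contractive projection.
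\end{cor}

\begin{proof}
We may assume that $\e$ is small. For $V=2T-I$ we have $\|V^2-I\|\le4\e$, so \eqref{riesz} defines a projection within $C\e$ of $T$. Apply Theorem~\ref{main} to it.
\end{proof}

\begin{rem}
The exponent in Theorem~\ref{main} cannot exceed $1/2$. On $\ell_p^2$ let
$$P_tx=\tfrac12\big((1+t)x_1+(1-t)x_2\big)\,(1,1),$$
so that $\|P_t\|=1+O(t^2)$ as $t\to0$. A contractive projection $E$ with $\gamma=\|E-P_t\|$ small has rank one, so $Ex=\ip x{Jy}y$ for a unit vector $y$. We can take $y$ within $C\gamma$ of $2^{-1/p}(1,1)$. Since $J$ is Lipschitz near that point, $\|E-P_0\|\le C\gamma$, and hence $|t|\le C\gamma$.

We do not determine the best exponent. Projections with nonseparable range are also not covered, since separability is used in the proof of Proposition~\ref{algebra}.
\end{rem}

\end{document}
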